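# The Rate Region of Two-Terminal Function Computation Is Uncomputable, With or Without Cooperation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two transmitters observe correlated memoryless sources, the first may send a private message to the second, and a receiver must compute a function of the sources. Sefidgaran and Tchamkerten gave a single-letter inner bound for this network and proved it tight in several cases. This paper shows that no computable refinement of their bound is tight in general. Approximating the rate region within any additive constant is as hard as the halting problem. This holds even when the function is the quotient $xy^{-1}$ in a finite group, and it also holds when there is no cooperation link. As a consequence, every single-letter or finite-letter inner bound with computably bounded auxiliary alphabets is beaten, by an arbitrarily large number of bits, by group codes that use no cooperation. The rate distortion region is uncomputable as well.

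## I. Introduction

The rate region for computing a function of two separately encoded sources is known in several situations. Slepian and Wolf [2] treated the identity function. Gel'fand and Pinsker [3] and Han and Kobayashi [4] found further classes in which random binning is optimal, and Orlitsky and Roche [5] solved the point-to-point problem.

Körner and Marton [6] showed that linear codes can beat random binning for the modulo-two sum. Ahlswede and Han [7] combined the two techniques, and codes over abelian and non-abelian groups were developed in [8], [9]. Recently, Tsujino and Watanabe [10], following Kakishima and Watanabe, showed that multi-letter Ahlswede–Han codes beat the Slepian–Wolf sum rate for the binary sum whenever any code does.

Sefidgaran and Tchamkerten [1] added a cooperation link. Transmitter-$X$ first talks to transmitter-$Y$ at rate $R_0$, and the two then talk to the receiver at rates $R_X$ and $R_Y$. Their main result [1, Theorem 1] is an inner bound with four auxiliary random variables. It is tight for partially invertible functions, for full cooperation, for one- and two-round point-to-point communication, and for the cascade network.

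The natural goal is to enlarge this bound until it is tight for all sources and functions. We prove that this is impossible:

- no algorithm approximates the rate region within any fixed number of bits;
- no algorithm approximates the minimum sum rate of the classical problem without cooperation;
- every inner bound that can be evaluated misses the region by an unbounded amount.

Earlier negative results are of two kinds. Some show that one particular bound is not tight, as [6] does for random binning and [11] does for Marton's broadcast bound. Others, such as Li's theorem on network coding [12], prove an exact question undecidable for networks whose size grows with the instance. Here the network has three nodes, the sources are i.i.d., and even approximation is impossible. The alphabets do grow with the instance, so nothing is claimed about a fixed alphabet such as that of the binary sum.

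We reduce from the subgroup tests of Bowen, Chapman, Lubotzky and Vidick [14], [15]. In outline, each source symbol consists of a short state and a long vector on which the state acts. Transmitter-$Y$ can save rate by revealing its states only up to a subspace, as is done with adjacent parities in [10]. Entropic sumset inequalities [16], [17] show that the code for the vectors must then be almost invariant under the hidden states. The action is designed so that such codes encode permutations of the time indices, and the largest saving is available only if these permutations pass the test.

Section II states the problem and the results we quote. Section III presents the new results, and Section IV proves them.

## II. Problem Statement and Preliminaries

Logarithms are binary and $[n]=\{1,\dots,n\}$. The pair $(X,Y)\sim P_{XY}$ takes finitely many values, and $\mathbf X,\mathbf Y$ denote $n$ independent copies.

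**Definition 1 (Code and rate region [1]).** An $(n,R_0,R_X,R_Y)$ code has messages
$$C_0=\varphi_0(\mathbf X),\qquad C_X=\varphi_X(\mathbf X),\qquad C_Y=\varphi_Y(C_0,\mathbf Y),$$
taking at most $2^{nR_0}$, $2^{nR_X}$ and $2^{nR_Y}$ values. The receiver estimates $f(\mathbf X,\mathbf Y)$ from $(C_X,C_Y)$. A triple is *achievable* if it has codes whose block error probability vanishes as $n\to\infty$. The *rate region* $\mathcal R(P_{XY},f)$ is the closure of the set of achievable triples.

**Definition 2 (Refutable bound).** A family of sets $\mathcal I(P_{XY},f)\subseteq\mathbb R^3$ is *refutable* if some algorithm, given $f$, a rational $P_{XY}$ and a rational triple, halts exactly when the triple is not in $\mathcal I(P_{XY},f)$.

The usual single-letter and finite-letter regions are refutable. Suppose membership means that some auxiliary variables satisfy finitely many non-strict rational linear inequalities in rates and entropies. Markov chains and functional dependence are conditions of this type. Suppose also that the number of letters and the auxiliary alphabets have computable bounds. For a triple outside the region, the largest violation has a positive minimum over the compact set of distributions, and a search over finer and finer grids detects this.

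A *test* consists of a finite set $\mathcal S$, a finite set $\mathcal W$ of reduced words in the free group on $\mathcal S$, and a family $\mathcal A$ of subsets of $\mathcal W$. When the free group acts on a finite set, a point $x$ *passes* if $\{u\in\mathcal W:ux=x\}\in\mathcal A$. We may assume that $\mathcal W$ is closed under prefixes and contains the empty word $1$.

**Theorem A ([14], [15]).** *From a Turing machine $M$ one can compute a test and a rational $\varepsilon_0>0$ with the following properties. If $M$ halts, there is a nonempty finite action in which every point passes. Otherwise, in every finite action, at least a fraction $\varepsilon_0$ of the points fail.*

This is the reduction from tailored games to subgroup tests in [14], composed with [14, Theorem 7.4], which is proved in [15]. A test there is a distribution over finitely many challenges. Requiring all challenges at once gives the form above.

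For random variables in a finite abelian group, the *Ruzsa distance* is
$$d[A;A']=H(A-A')-\tfrac12H(A)-\tfrac12H(A'),$$
evaluated on independent copies. It is symmetric, nonnegative, and satisfies the triangle inequality. It is unchanged by translating either variable or by applying one automorphism to both. We use three inequalities from [16] and [17, Appendix A]. If $A''$ is independent of $(A,A')$, then
$$H(A-A')+H(A'')\le H(A-A'')+H(A''-A').\tag{1}$$
If $A,A',A''$ are independent, then
$$H(A+A'+A'')+H(A)\le H(A+A')+H(A+A'').\tag{2}$$
For any pair $(A,A')$, the entropic Balog–Szemerédi–Gowers lemma states that
$$\mathbb E_{v\sim A+A'}\,d\big[(A|A+A'=v);(A'|A+A'=v)\big]\le 3I(A;A')+2H(A+A')-H(A)-H(A').\tag{3}$$

## III. Results

### A. Computation

**Theorem 1 (Uncomputability).** *From a Turing machine $M$ and an integer $B\ge1$ one can compute a finite group $G$ of prime power order, a rational distribution $P_{XY}$ on $G\times G$, and rationals $R_X^\circ,R_Y^\circ$ such that, for $f(x,y)=xy^{-1}$:*

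1. *if $M$ halts, then $(0,R_X^\circ,R_Y^\circ)$ is achievable;*
2. *otherwise, every $(R_0,R_X,R_Y)\in\mathcal R(P_{XY},f)$ with $R_0\le B$ satisfies $R_X+R_Y>R_X^\circ+R_Y^\circ+B$.*

Thus neither the rate region nor the minimum sum rate without cooperation can be approximated within an additive constant.

**Corollary 1 (Every refutable inner bound is loose).** *Let $\mathcal I\subseteq\mathcal R$ be refutable. For every integer $B\geq1$ there are $P_{XY}$, $f$ and an achievable triple $(0,R_X,R_Y)$ such that $(B,R_X+B,R_Y+B)\notin\mathcal I(P_{XY},f)$. In particular, $\mathcal R$ is not refutable.*

The corollary applies to [1, Theorem 1] under any computable bound on the alphabet of $U$, the one auxiliary variable for which [1] gives no bound. It also applies to the $k$-letter extensions of that theorem, and to any combination with structured codes that yields a refutable region. It does not exclude formulas with unbounded auxiliary alphabets, such as those of [13], but it shows that a correct formula cannot be evaluated.

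Theorem 1 follows from a combinatorial reduction, an inner bound and a converse. All three concern the following objects.

**Definition 3 (System).** Fix a prime $p$, an integer $q$ and a finite $\mathbb F_p$-vector space $K$. A *register* is a linear map $F:K\to\mathbb F_p^q$. Applied coordinatewise, it sends $\Delta\in K^n$ to a function $F(\Delta)$ on $\Omega_n=[n]\times[q]$. We write $|F(\Delta)|$ for the size of its support, and call $k$ the *color* of the point $(i,k)\in\Omega_n$.

A *comparison* is a list of registers $\Gamma=(F_1,\dots,F_r;F_0)$ together with a *level* $l_\Gamma\in[p-1]$. Its *demand* and *supply* are
$$\operatorname{dem}_\Gamma(\Delta)=\Big|\bigcap_{j=1}^r\operatorname{supp}F_j(\Delta)\Big|,\qquad \operatorname{sup}_\Gamma(\Delta)=|F_0(\Delta)|.$$
A *system* is a finite list of comparisons. For $i\in[p-1]$ put
$$\Phi_i(\Delta)=\sum_{\Gamma:\,l_\Gamma\ge i}(l_\Gamma-i+1)\big(\operatorname{dem}_\Gamma(\Delta)-\operatorname{sup}_\Gamma(\Delta)\big).$$

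- A subspace $\mathcal K\subseteq K^m$ is *matched* if for each comparison there are a permutation $\pi$ of $\Omega_m$ and indices $j(x)\in[r]$ such that $F_{j(x)}(\Delta)(x)=F_0(\Delta)(\pi x)$ for all $x\in\Omega_m$ and $\Delta\in\mathcal K$.
- A set $\mathcal K\subseteq K^n$ is *$\eta$-balanced* if $\Phi_i(t-t')\le\eta n$ for all $i$ and all $t,t'\in\mathcal K$.

**Theorem 2 (From tests to systems).** *From $M$ one can compute a system, a positive integer multiple $h$ of $\log p$, and a rational $\eta\in(0,1)$ with the following properties. If $M$ halts, then for some $m$ there is a matched subspace of $K^m$ of size $2^{mh}$. Otherwise, for every $n$, every $\eta$-balanced subset of $K^n$ has size at most $2^{n(h-\eta)}$.*

We now associate a source with a system. Let $\mathbb F$ be a finite field of characteristic $p$, and let $L=\log|\mathbb F|$.

For each comparison $\Gamma$, each $k\in[q]$ and each $j\in\{0,\dots,r\}$, take a copy of $\mathbb F[z]/(z^{l_\Gamma+1})$, called a *strand*. Let $t\in K$ act on it as multiplication by $(1+z)^{F_j(t)_k}$. This is a group action because $(1+z)^p=1$ in that ring. The $r+1$ strands with the same $(\Gamma,k)$ form a *site*. Let $V_0$ be the direct sum of all strands, let $V=V_0\oplus V_0$, and write $g(t)$ for the action on $V$.

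Let $\Pi:V_0\to\mathbb F^{\nu_0}$ be the surjective linear map that records, at each site:

- the sum of the constant coefficients of strands $1,\dots,r$ (the *demand form*);
- the coefficients of $z,\dots,z^{l_\Gamma}$ in strand $0$ (the *supply forms*).

Thus $\nu_0=q\sum_\Gamma(l_\Gamma+1)$. For $\kappa\in\mathbb F$ define
$$\Pi_\kappa(v,v')=\Pi v+\kappa\Pi v',\qquad W_\kappa=\ker\Pi_\kappa,\qquad \nu=\nu_0L,\qquad \omega=\log|W_\kappa|=\log|V|-\nu .$$

Let $t,\beta,\kappa$ be independent and uniform on $K,V,\mathbb F$. Independently, let $e$ be $0$ with probability $1-\gamma$ and uniform on $K$ with probability $\gamma$, and write $h_e=H(e)$. Given these variables, let $w$ be uniform on $W_\kappa$. Put $s=t+e$ and $\alpha=\beta+g(-s)w$. The sources and the function are
$$X=(s,\kappa,\alpha),\qquad Y=(t,\beta),\qquad f(X,Y)=\big(s-t,\ \kappa,\ g(s)(\alpha-\beta)\big).\tag{4}$$
The value of $f$ is $Z=(e,\kappa,w)$. If we identify $X$ with $(g(s)\alpha,s,\kappa)$ and $Y$ with $(g(t)\beta,t,0)$ in the group $(V\rtimes K)\times\mathbb F$, then $f(X,Y)=XY^{-1}$. Define
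$$R_X^*=L+\omega+h_e,\qquad R_Y^*=\omega+\log|K|-h+h_e .$$

**Theorem 3 (Inner bound).** *If some $K^m$ has a matched subspace of size $2^{mh}$, then $(0,R_X,R_Y)$ is achievable for (4) whenever $R_X>R_X^*$ and $R_Y>R_Y^*$.*

**Theorem 4 (Converse).** *From a system and a rational $\eta\in(0,1)$ one can compute rationals $\gamma,\rho>0$ and a field $\mathbb F$ with the following property. Suppose that, for every $n$, every $\eta$-balanced subset of $K^n$ has size at most $2^{n(h-\eta)}$. Then no code for (4) of length $n>4/\eta$ satisfies*
$$R_0\le\rho,\qquad R_X+R_Y\le R_X^*+R_Y^*+\rho,\qquad H(\mathbf Z|C_X,C_Y)\le n\rho.\tag{5}$$

### B. Rate Distortion

In the rate distortion problem of [1], take $f_1=f$ with Hamming distortion at most $D_1$, and let $f_2$ be constant.

**Corollary 2.** *Theorem 1 holds for the rate distortion region, with a rational $D_1>0$ that is also computed from $M$ and $B$.*

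## IV. Analysis

### Proof of Theorem 1 and the corollaries

Apply Theorem 2 and then Theorem 4. Choose rationals $R_X'\in(R_X^*,R_X^*+\rho/4)$ and $R_Y'\in(R_Y^*,R_Y^*+\rho/4)$.

If $M$ halts, $(0,R_X',R_Y')$ is achievable by Theorem 3. Otherwise, Fano's inequality and Theorem 4 show that every point of the region with $R_0<\rho$ has $R_X+R_Y\ge R_X'+R_Y'+\rho/2$.

Now treat $k$ independent copies of the source as one symbol, where $k\rho/2>B$. This multiplies the region by $k$ and replaces the group by its $k$th power. Theorem 1 follows with $R_X^\circ=kR_X'$ and $R_Y^\circ=kR_Y'$.

If Corollary 1 failed for some $B$, apply Theorem 1 with $2B$. The triple $(B,R_X^\circ+B,R_Y^\circ+B)$ would lie outside $\mathcal I$ exactly when $M$ does not halt. Non-halting would then be semi-decidable, which is false.

For Corollary 2, choose $D_1$ so small that, by the symbolwise Fano inequality, distortion at most $D_1$ implies the last condition in (5). The codes of Theorem 3 have vanishing distortion. ∎

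### Proof of Theorem 2

Take the test of Theorem A and put $q=2|\mathcal W|+1$. Let $K$ be a product of copies of $\mathbb F_p^q$, whose projections are the registers
$$T,\qquad U_a,\ U_a'\quad(a\in\mathcal S),\qquad T_u^k\quad(u\in\mathcal W\setminus\{1\},\ k\in[q]).$$
Let $1_kF$ be the register $F$ with all colors other than $k$ set to zero, and put $T_1^k=1_kT$. Call $T$ and the $U_a$ *free*, and put $h=q(1+|\mathcal S|)\log p$.

Consider the following *equalities*, for all $a$ and $k$ and all $u$ with $u,ua\in\mathcal W$:
$$|U_a'|=|U_a|,\qquad |T_{ua}^k|=|T_u^k|,\qquad |U_a'+T_{ua}^k|=|U_a+T_u^k|.\tag{6}$$
Number them $1,\dots,I$. If equality number $\iota$ is $|F|=|F'|$, include the comparison $(F;F')$ at level $2\iota+1$ and three copies of $(F';F)$ at level $2\iota$. At level $1$ include the following comparisons, all with $F_0=0$:

- (P1) $(1_kT_u^k,\ T_u^k-T;\ 0)$, for all $u$ and $k$;
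- (P2) $\big((T_u^{\chi(u)})_{u\in\mathcal W};\ 0\big)$, for all $\chi:\mathcal W\to[q]$ with $\{u:\chi(u)=\chi(1)\}\notin\mathcal A$.

The number $I$ does not depend on $p$. Choose a prime $p>2I+1$.

**The halting case.** Take an action on $m$ points, all of which pass. Color the points greedily with $q$ colors so that $x$ and $ux$ have different colors whenever $u\in\mathcal W$ and $ux\ne x$. Take $q$ disjoint copies with the colors shifted cyclically. Each color now occurs $m$ times, so we may identify the resulting set with $\Omega_m$.

Let $\mathcal K$ be the subspace in which the free registers are arbitrary and
$$U_a'(x)=U_a(ax),\qquad T_u^k(x)=T(ux)\cdot\mathbb 1\{ux\text{ has color }k\}.$$
It has size $2^{mh}$. The comparisons coming from (6) are matched by $\pi=a$ or $\pi=a^{-1}$.

In (P1), the first register vanishes at $x$ unless $x$ and $ux$ both have color $k$. In that case $ux=x$, and the second register vanishes at $x$. In (P2), since $x$ passes, some $ux$ has a color different from $\chi(u)$, and then $T_u^{\chi(u)}$ vanishes at $x$. Hence $\mathcal K$ is matched.

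**The non-halting case.** Let $\mathcal K\subseteq K^n$ be $\eta$-balanced with $\log|\mathcal K|>n(h-\eta)$. Put $\theta=\eta^{1/8}$. All constants in $O(\cdot)$ are computable from the test. We construct an action on $\Omega_n$ in which only $O(\theta n)$ points fail. This contradicts Theorem A once $\eta$ is below a computable threshold.

Let $E_\iota(\Delta)$ be the left side minus the right side of equality $\iota$. Up to fixed integer combinations of the $E_{\iota'}$ with $\iota'>\iota$, we have $\Phi_{2\iota+1}=E_\iota$ and $\Phi_{2\iota}=-E_\iota$. By downward induction, each equality in (6) holds within $O(\eta n)$ on $\mathcal K-\mathcal K$. The bound on $\Phi_1$ then shows that (P1) and (P2) have demand $O(\eta n)$ there. Since $\mathcal W$ is prefix closed, on $\mathcal K-\mathcal K$ we also have
$$|U_a'|\le|U_a|+O(\eta n),\qquad |T_u^k|\le|T|+O(\eta n).\tag{7}$$

*Step 1: parametrizing $\mathcal K$.* By (7), elements of $\mathcal K$ with the same free part are at Hamming distance $O(\eta n)$. At most $2^{O(\sqrt\eta\,n)}$ elements therefore share a free part, and the free parts form a set of density at least $2^{-O(\sqrt\eta\,n)}$.

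In a uniform product space with $n'$ coordinates, the mean Hamming distance to a set of density $\exp(-\delta)$ is at most $\sqrt{n'\delta/2}$ [18]. So there is a map $\tau$ from free parts into $\mathcal K$ such that, for uniform $\xi=(\xi_T,(\xi_{U_a})_a)$, the free part of $\tau(\xi)$ is at mean distance $O(\theta^2n)$ from $\xi$.

For any coupling $(\xi,\xi')$ of two uniform vectors, put $\partial F=\operatorname{supp}F(\tau(\xi)-\tau(\xi'))$. For two random sets, $\approx$ means that their symmetric difference has mean size $O(\theta n)$. For a free register $F$ we have $\partial F\approx\operatorname{supp}(\xi_F-\xi'_F)$, even with error $O(\theta^2n)$.

*Step 2: the permutations.* Fix $a$, and let $G_x(\xi)=U_a'(\tau(\xi))(x)$. Let $w_x^j$ be the sum over $v\in\mathbb F_p$ of the squared norm of the degree-$j$ part of $\mathbb 1\{G_x=v\}$, in the orthogonal decomposition on the product space. Then $\sum_jw_x^j=1$ and $w_x^0\ge1/p$.

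Obtain $\xi'$ by keeping each coordinate of $\xi$ with probability $\sigma$ and resampling it otherwise. The first equality in (6) gives
$$\operatorname{avg}_x\sum_j\sigma^jw_x^j=\operatorname{avg}_x\Pr\{G_x(\xi)=G_x(\xi')\}=\sigma+\frac{1-\sigma}p+O(\theta^2).$$
Taking $\sigma=0$ and $\sigma=1/2$ shows that $w_x^0-1/p+\sum_{j\ge2}w_x^j$ has average $O(\theta^2)$. By Lemma 1 in the Appendix, $G_x$ agrees with a bijective function of a single coordinate $\xi_{b(x)}$, with average error probability $O(\theta)$. Hence, for every coupling,
$$\partial U_a'\approx\{x:\xi_{b(x)}\ne\xi'_{b(x)}\}.$$

Adding $1$ to all coordinates outside the block $\xi_{U_a}$ shows, by (6), that $b(x)$ lies in this block for all but $O(\theta n)$ points. Adding $1$ to exactly those coordinates of the block that $b$ misses shows that there are $O(\theta n)$ of them. So $b$ agrees with a permutation of $\Omega_n$ outside $O(\theta n)$ points. Let $a$ act by this permutation. Then $\partial U_a'\approx a^{-1}\partial U_a$ for every coupling.

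*Step 3: the words.* By (7), replacing $\xi$ by another uniform vector with the same block $\xi_T$ changes $T_u^k(\tau(\xi))$ in $O(\theta n)$ places on average. So, up to $\approx$, the set $\partial T_u^k$ depends only on $(\xi_T,\xi_T')$, and we may choose the other blocks as we like.

Fix $k$ and $u,ua\in\mathcal W$. Let $\Psi(\xi_T)=T_u^k(\tau(\xi_T,\xi^\circ))$, where $\xi^\circ$ is an independent uniform choice of the other blocks. Draw the other blocks of $\xi$ independently and uniformly. Give $\xi'$ the same ones, except that
$$\xi'_{U_a}=\xi_{U_a}+\Psi(\xi_T)-\Psi(\xi_T').$$
Then $\xi'$ is uniform and $\partial(U_a+T_u^k)\approx\emptyset$. By (6), $\partial(U_a'+T_{ua}^k)\approx\emptyset$. Therefore
$$\partial T_{ua}^k\approx\partial U_a'\approx a^{-1}\partial U_a\approx a^{-1}\partial T_u^k .$$
These relations connect every word of $\mathcal W$ to $1$. Hence, for every coupling,
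$$\partial T_u^k\approx\{x:\ ux\text{ has color }k\text{ and }\xi_T(ux)\ne\xi_T'(ux)\}.\tag{8}$$

*Step 4: the test.* First add $1$ to every coordinate of $\xi_T$. By (8) and (P2), for all but $O(\theta n)$ points $x$, the set of $u$ for which $ux$ has the color of $x$ belongs to $\mathcal A$.

Next add independent fair bits to $\xi_T$. If $ux\ne x$ and both points have color $k$, then with probability $1/4$ the value at $ux$ changes and the value at $x$ does not. Up to the error in (8), $x$ then counts towards the demand of (P1). So there are only $O(\theta n)$ such points. Every remaining point passes. ∎

### Proof of Theorem 3

In $V^m$ the sites are indexed by pairs $(\Gamma,x)$ with $x\in\Omega_m$. Let $\mathcal K$ be matched. For each $(\Gamma,x)$, consider the vectors in the first copy of $V_0^m$ that carry the same polynomial $a_{\Gamma,x}(z)$ in strand $j(x)$ of $(\Gamma,x)$ and in strand $0$ of $(\Gamma,\pi x)$, and vanish elsewhere. Let $\mathcal N$ be the direct sum of these spaces.

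The space $\mathcal N$ has dimension $m\nu_0$, so it has $2^{m\omega}$ cosets. Since $\mathcal K$ is matched, $g(\Delta)\mathcal N=\mathcal N$ for $\Delta\in\mathcal K$. Thus $g(t)\mathcal N$ depends only on $t+\mathcal K$.

For all $s\in K^m$ and $\kappa\in\mathbb F^m$, the map $\Pi_\kappa g(s)$ is injective on $\mathcal N$. Indeed, suppose it kills a vector of $\mathcal N$. The demand form at $(\Gamma,x)$ gives $a_{\Gamma,x}(0)=0$. The supply forms at $(\Gamma,\pi x)$ then show that a unit multiple of $a_{\Gamma,x}$ is zero. Hence $g(s)\mathcal N\cap W_\kappa=\{0\}$.

*Encoding.* In each block of $m$ symbols, transmitter-$X$ sends $\kappa$ and the index of $g(s)\alpha$ modulo $g(s)\mathcal N$. Transmitter-$Y$ sends $t+\mathcal K$ and the index of $g(t)\beta$ modulo $g(t)\mathcal N$. Over many blocks, both also send the same linear hash of their state sequences, at a rate slightly above $h_e$. Leftover symbols are sent uncoded. The rates approach $R_X^*$ and $R_Y^*$.

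*Decoding.* As in [6], the difference of the hashes reveals the sequence $e$ with vanishing error probability. In each block the receiver then knows $s+\mathcal K$, and hence $g(s)\mathcal N$. It applies $g(e)$ to the coset from transmitter-$Y$ and subtracts the result from the coset from transmitter-$X$. This gives $w+g(s)\mathcal N$, which determines $w\in W_\kappa$. ∎

### Proof of Theorem 4

Choose a rational $\gamma>0$ with $h_e\le\eta/8$. Choose $N\ge\dim V+2$ with $|K|(1-\gamma)^{2N}\le\eta/32$, and put $\rho=\eta/(8(N+6))$. None of these depends on $\mathbb F$. The field, with $|\mathbb F|\ge32/\eta$, is chosen last.

Suppose a code satisfies (5). From now on $X,Y,Z,t,\beta,\dots$ denote blocks of length $n$. We write $A\lesssim A'$ if $A\le A'+cn$, where $c$ is computable from the system and $\eta$ and is **independent of $\mathbb F$**, of $n$ and of the code. The message $C_0$ and every $K^n$-valued variable have entropy $\lesssim0$. We freely add or remove a bounded number of them in such estimates.

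We need one algebraic fact. For single symbols $s,s'\in K$ and $\kappa\ne\kappa'$,
$$\big(\Pi_\kappa g(s),\Pi_{\kappa'}g(s')\big)\text{ is onto};\quad\text{equivalently,}\quad g(-s)W_\kappa+g(-s')W_{\kappa'}=V.\tag{9}$$
To see this, take a linear relation between the two maps, with coefficient vectors $y,y'$. On the two copies of $V_0$ it reads $y\Pi g(s)=-y'\Pi g(s')$ and $\kappa y\Pi g(s)=-\kappa'y'\Pi g(s')$. Since $\Pi$ is onto, $y=y'=0$.

**Step 1: consequences of the rates.** Put $C=(C_0,C_Y)$ and $C'=(C_0,C_X)$. Note that $Y$ is independent of $Z$, that $(s,\alpha)$ is uniform and independent of $Z$, and that $H(Z)=n(h_e+L+\omega)$. Each of $(X,C_Y)$ and $(Y,C')$ determines the receiver's messages. Hence
$$H(C_Y|X,t)\ge n(\omega-\rho),\qquad H(C'|Y)\gtrsim n(\omega+L),\qquad H(C'|Y,\kappa)\gtrsim n\omega.\tag{10}$$
Together with the sum rate in (5), this gives $H(C)\lesssim n\omega$ and $H(C')\lesssim n(\omega+L)$.

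Since $C$ is a function of $(C_0,Y)$, both $I(C;Z)$ and $I(C;Z|t)$ are at most $n\rho$. Therefore
$$\begin{aligned}H(C'|C,Z)&\le H(C')+n\rho-H(Z|C)\lesssim0,\\ H(C|C',Z)&\le H(C)+n\rho-H(Z|X)\lesssim0.\end{aligned}\tag{11}$$
Also $H(C|\beta)\lesssim0$ and $H(C'|\alpha,\kappa)\lesssim0$. With (10), we obtain
$$I(C;X)\lesssim0,\qquad H(\beta|C)\lesssim n\nu,\qquad H(\alpha|C',\kappa)\lesssim n\nu.\tag{12}$$

**Step 2: a Markov chain.** Start from $Y^0=Y$ and keep $C_0$ fixed. For $i=1,\dots,N$, draw $X^i$ from $P_{X|Y,C_0}(\cdot|Y^{i-1},C_0)$, and then $Y^i$ from $P_{Y|X}(\cdot|X^i)$. Since $C_0$ is a function of $X$, each of $(X^i,Y^{i-1},C_0)$ and $(X^i,Y^i,C_0)$ has the law of $(X,Y,C_0)$. Let $\zeta$ list the values of $f$ on these $2N$ pairs. Write $Y^N=(t^N,\beta^N)$ and $C^N=(C_0,\varphi_Y(C_0,Y^N))$.

Let $\tilde P$ be the law of the chain run without conditioning on $C_0$. The divergence of the joint law of the actual chain and $C_0$ from $\tilde P\times P_{C_0}$ equals
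$$I(Y;C_0)+N\,I(X;C_0|Y)\le(N+1)n\rho.$$
Under $\tilde P$, the list $\zeta$ is independent of $Y$. Hence $I(Y;\zeta)\lesssim0$ for the actual chain.

Under $\tilde P$ the $n$ coordinates are independent. In one coordinate, $t^N$ is uniform outside an event of probability $(1-\gamma)^{2N}$. By (9), given all the states, $\beta^N$ is uniform unless all $N$ values of $\kappa$ coincide. So the $N$-step transition probability of one coordinate is at most the uniform probability times
$$\big(1+|K|(1-\gamma)^{2N}\big)\big(1+|V||\mathbb F|^{1-N}\big)\le2^{\eta/8}.$$
Comparing the law of $(Y,Y^N)$ given $C_0$ with the uniform product law, we get
$$I(Y;Y^N|C_0)\le n\big((N+1)\rho+\eta/8\big).\tag{13}$$

Applying (11) to each transition gives $H(C^N|C,\zeta)\lesssim0$. Put $\Xi_0=(C,C^N,t,\zeta)$. This variable determines $t^N$ and $v=\beta^N-\beta$, and
$$H(\beta|\Xi_0)\gtrsim H(\beta|\zeta)-H(C)\gtrsim n\nu.\tag{14}$$

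**Step 3: the code consists of approximate cosets.** Put $\Theta=(C,t,C^N,t^N)$ and $\Lambda=(\Theta,v)$. The chain defines a channel from $(Y,C_0)$ to $\Lambda$. We call an output of this channel a *refinement* of $(Y,C_0)$. Let $\mu_\lambda$ be the law of $\beta$ given $\Lambda=\lambda$. By (12) and (14),
$$n\nu\lesssim H(\beta|\Lambda)\le H(\beta|C)\lesssim n\nu,\qquad I(Y;\Lambda|C)\lesssim0.\tag{15}$$

Both $H(\beta|\Theta)$ and $H(\beta^N|\Theta)$ lie between $H(\beta|\Lambda)$ and $H(\beta|C)$. Hence
$$H(v|\Theta)=H(\beta,\beta^N|\Theta)-H(\beta|\Lambda)\lesssim n\nu .$$
Moreover, $I(\beta;\beta^N|\Theta)\le I(Y;Y^N|C_0)\lesssim0$. Applying (3) to $(\beta,-\beta^N)$ given $\Theta$ yields $\mathbb E\,d[\mu_\Lambda;-\mu_\Lambda]\lesssim0$. By the triangle inequality,
$$\mathbb E\,d[\mu_\Lambda;\mu_\Lambda]\lesssim0.\tag{16}$$

*Claim.* Let $(Y_1,C_0)$ and $(Y_2,C_0)$ both have the law of $(Y,C_0)$. Write $Y_i=(t_i,\beta_i)$ and $C_i=(C_0,\varphi_Y(C_0,Y_i))$ for $i=1,2$. Suppose that $\Xi$ determines $C_1,C_2,t_1,t_2$, an automorphism $\phi$ of $V^n$ and a vector $v'$ with $\beta_2=\phi\beta_1+v'$. Suppose also that $H(\beta_1|\Xi)\gtrsim n\nu$. If $\Lambda_1,\Lambda_2$ are refinements drawn with fresh randomness, then
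$$\mathbb E\,d[\phi\mu_{\Lambda_1};\mu_{\Lambda_2}]\lesssim0.$$

*Proof.* Put $\Xi^+=(\Xi,\Lambda_1,\Lambda_2)$. By (15),
$$I(\beta_1;\Lambda_1,\Lambda_2|\Xi)\le\sum_{i=1}^2\big(H(\Lambda_i|C_i)-H(\Lambda_i|Y_i,C_0)\big)=2I(Y;\Lambda|C)\lesssim0 .$$
So $H(\beta_2|\Xi^+)=H(\beta_1|\Xi^+)\gtrsim n\nu$.

Let $\mu_i^+$ be the law of $\beta_i$ given $\Xi^+$, and let $\tilde\beta$ be a fresh sample from $\mu_{\Lambda_i}$. Since $H(\beta_i-\tilde\beta|\Xi^+)\le H(\beta_i-\tilde\beta|\Lambda_i)$, we have
$$\mathbb E\,d[\mu_i^+;\mu_{\Lambda_i}]\le\mathbb E\,d[\mu_\Lambda;\mu_\Lambda]+\tfrac12\big(H(\beta|\Lambda)-H(\beta_i|\Xi^+)\big)\lesssim0 .$$
As $\mu_2^+$ is a translate of $\phi\mu_1^+$, the triangle inequality and (16) prove the claim. □

We also record that the forms known to transmitter-$X$ are nearly uniform given $\Lambda$. Draw $\Lambda$ independently of $X$ given $(Y,C_0)$, and define
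$$\varepsilon(\lambda)=n\nu-H\big(\Pi_\kappa g(s)\beta\,\big|\,\Lambda=\lambda,s,\kappa\big)\ge0 .$$
The vector $\Pi_\kappa g(s)\beta=\Pi_\kappa g(s)\alpha$ is a function of $X$ and is uniform given $(s,\kappa)$. By (12) and (15),
$$\mathbb E\,\varepsilon(\Lambda)\le I(X;\Lambda)\le I(X;C)+I(Y;\Lambda|C)\lesssim0.\tag{17}$$

**Step 4: much of the state stays hidden.** Run a new chain from $(Y,C_0)$ with fresh randomness, and let $\Lambda^*$ be a fresh refinement of its endpoint $(Y^N,C_0)$. Then $\Lambda^*$ has the same law as $\Lambda$. By (14) and the Claim, a fresh refinement $\Lambda$ of $(Y,C_0)$ satisfies
$$\mathbb E\,d[\mu_\Lambda;\mu_{\Lambda^*}]\lesssim0.\tag{18}$$

Put $E^\circ=(C_0,C_X,C_Y,Z)$ and $E=(E^\circ,\Lambda^*)$. By (5), $H(E^\circ)\le n(R_X^*+R_Y^*+3\rho)$. By Step 1,
$$H(E^\circ|t)\ge H(Z)+H(C_Y|t,Z)\ge n(h_e+L+2\omega-2\rho).$$
Hence $H(t|E^\circ)=H(t)+H(E^\circ|t)-H(E^\circ)\ge n(h-h_e-5\rho)$.

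Since $\Lambda^*$ is independent of $E^\circ$ given $(Y,C_0)$, we have $I(Y;\Lambda^*|E^\circ)\le I(Y;Y^N|C_0)$. By (13) and the choice of parameters,
$$H(t|E)\ge n(h-\eta/2).\tag{19}$$
Similarly, by (11) and (13),
$$H(\beta|E,t)\gtrsim n\log|V|-H(C)-H(C'|C,Z)\gtrsim n\nu.\tag{20}$$

**Step 5: hidden differences preserve the code.** For each value of $E$, choose *any* coupling $(t,t')$ of the conditional law of $t$ with itself. Given $(E,t,t')$, draw $\beta$ and $\beta'$ independently from $P_{\beta|E,t}(\cdot|E,t)$ and $P_{\beta|E,t}(\cdot|E,t')$.

Then $Y=(t,\beta)$ and $Y'=(t',\beta')$ both have the original joint law with $E$. Together with $Z$ they determine $X$ and $X'=(s',\kappa,\alpha')$. The two source pairs produce the same three messages. We show that, uniformly over the coupling, $\Delta=t-t'$ satisfies
$$\mathbb E\,d[g(\Delta)\mu_{\Lambda^*};\mu_{\Lambda^*}]\lesssim0.\tag{21}$$

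Put $b=g(s)\beta$ and $a=g(s)\alpha=b+w$, and define $b',a'$ likewise. Let $\delta=b'-b=a'-a$. The vector $b$ is uniform and independent of $(\kappa,w)$. Since the messages coincide, (12) gives
$$H(b,b')\lesssim n\log|V|+n\nu,\qquad H(a,a'|\kappa)\lesssim n\log|V|+n\nu .$$
On the other hand, (20) gives
$$H(a,a'|\kappa,w)=H(b,b'|\kappa,w)\ge n\log|V|+H(\beta'|\beta,E,t,t')\gtrsim n\log|V|+n\nu .$$
Therefore
$$I(\kappa,w;b,\delta)\lesssim0,\qquad I(w;a,\delta|\kappa)\lesssim0.\tag{22}$$

Using (22) and $\Pi_\kappa a=\Pi_\kappa b$, we get
$$\begin{aligned}I(b;\delta)&\le I(b;\delta|\kappa,w)=I(a;\delta|\kappa,w)\lesssim I(a;\delta|\kappa)\\ &\le I(\Pi_\kappa b;\delta|\kappa)+n\omega-H(w|\kappa,b,\delta)\\ &\lesssim I(\Pi_\kappa b;\delta|\kappa)=n\nu-H(\Pi_\kappa b|\delta,\kappa).\end{aligned}\tag{23}$$

Let $\tilde\kappa$ be a conditionally independent copy of $\kappa$ given $(b,\delta)$. Let $n_0$ be the mean number of coordinates in which $\kappa$ and $\tilde\kappa$ agree. By (22),
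$$nL\lesssim H(\tilde\kappa|\kappa)\le n+L(n-n_0).$$
So $\nu n_0=\nu_0Ln_0\lesssim0$. Also $I(b;\kappa,\tilde\kappa|\delta)\le2I(b;\kappa|\delta)\lesssim0$. By (9),
$$\begin{aligned}2H(\Pi_\kappa b|\delta,\kappa)&\ge H(\Pi_\kappa b,\Pi_{\tilde\kappa}b|\delta,\kappa,\tilde\kappa)\\ &\ge H(b|\delta,\kappa,\tilde\kappa)-n\log|V|+2n\nu-\nu n_0\\ &\gtrsim2n\nu-I(b;\delta).\end{aligned}$$
Combined with (23), this gives $I(b;\delta)\lesssim\frac12I(b;\delta)$. Thus $I(b;\delta)\lesssim0$.

Now put $\Xi=(C,\delta,t,t',e)$. Then
$$H(\beta|\Xi)\gtrsim H(b|\delta)-H(C)\gtrsim n\nu,\qquad \beta'=g(\Delta)\beta+g(-s')\delta .$$
By the Claim, fresh refinements $\Lambda,\Lambda'$ of $(Y,C_0)$ and $(Y',C_0)$ satisfy $\mathbb E\,d[g(\Delta)\mu_\Lambda;\mu_{\Lambda'}]\lesssim0$. Inequality (18) holds for both $\Lambda$ and $\Lambda'$, because $Y$ and $Y'$ have the same joint law with $E$. The triangle inequality gives (21).

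**Step 6: invariance implies balance.** Fix $\lambda$, $\Delta\in K^n$ and $i\in[p-1]$. Let $(S,s,\kappa)$ have the law of $(\beta,s,\kappa)$ given $\Lambda=\lambda$, so that $S\sim\mu_\lambda$. For $A$ independent of $(S,s,\kappa)$, put $\|A\|=H(S-A)-H(S)$.

Let $A_1,A_2$ be arbitrarily dependent, and let $S'$ be a fresh copy of $S$. By (1) and (2),
$$\begin{aligned}H(S-A_2-A_1)&\le H(S-A_2-S')+H(S'-A_1)-H(S'),\\ H(S-A_2-S')&\le H(S-A_2)+H(S-S')-H(S).\end{aligned}$$
That is,
$$\|A_1+A_2\|\le\|A_1\|+\|A_2\|+d[S;S].\tag{24}$$

Put $J=g(\Delta)-1$. Take independent copies $S_i,\dots,S_{p-1}$ of $S$, and let
$$A=\sum_{k=i}^{p-1}J^kS_k .$$
In characteristic $p$, each $J^k$ is a sum of at most $p^2$ terms $g(\Delta)^j$ with $0\le j<p$. For each term, $\|g(\Delta)^jS_k\|=d[S;g(\Delta)^jS]\le p\,d[S;g(\Delta)S]$. By (24),
$$\|A\|\le c_p\,d[S;g(\Delta)S],\tag{25}$$
where $c_p$ is computable from $p$.

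We next bound $\|A\|$ from below. On strand $j$ of site $(\Gamma,x)$, the operator $J$ is zero if $F_j(\Delta)(x)=0$. Otherwise it is multiplication by $z$ times a unit. Call the site *active* if the second case holds for all $j\in[r]$.

Consider the coefficients of $z^k$ in $A$ on strands $1,\dots,r$ of the active sites of level at least $k$, in both copies of $V_0$. They depend only on $S_i,\dots,S_k$. Given $S_i,\dots,S_{k-1}$, they determine the constant coefficients of $S_k$ on those strands.

Given $\kappa$, those constant coefficients of $S$ determine the demand forms of $\Pi_\kappa g(s)S$ at those sites. By the definition of $\varepsilon(\lambda)$, their entropy is at least $L\sum_{l_\Gamma\ge k}\operatorname{dem}_\Gamma(\Delta)-\varepsilon(\lambda)$. Summing over $k$ with the chain rule,
$$H(A)\ge L\sum_{l_\Gamma\ge i}(l_\Gamma-i+1)\operatorname{dem}_\Gamma(\Delta)-p\,\varepsilon(\lambda).\tag{26}$$

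Every strand of $A$ is a multiple of $z^i$, and strand $0$ of $(\Gamma,x)$ vanishes unless $F_0(\Delta)(x)\ne0$. The same is true of $g(s)A$. Writing $\tilde\Pi=\Pi_\kappa g(s)$, we obtain
$$H(\tilde\Pi A|s,\kappa)\le L\sum_{l_\Gamma\ge i}(l_\Gamma-i+1)\operatorname{sup}_\Gamma(\Delta).\tag{27}$$

Since $A$ is independent of $(S,s,\kappa)$,
$$\begin{aligned}H(S-A)&\ge H(\tilde\Pi(S-A)|s,\kappa)+H(S-A|\tilde\Pi(S-A),s,\kappa)\\ &\ge H(\tilde\Pi S|s,\kappa)+H(A|\tilde\Pi A,s,\kappa)\\ &=n\nu-\varepsilon(\lambda)+H(A)-H(\tilde\Pi A|s,\kappa).\end{aligned}$$
Combining this with (25)–(27) gives
$$L\,\Phi_i(\Delta)\le c_p\,d[\mu_\lambda;g(\Delta)\mu_\lambda]+(p+1)\varepsilon(\lambda)+H(\mu_\lambda)-n\nu .$$
Now average with $\lambda=\Lambda^*$ and $\Delta=t-t'$. By (15), (17) and (21), every coupling as in Step 5 satisfies
$$\mathbb E\,\Phi_i(t-t')\le cn/L.\tag{28}$$

**Step 7: conclusion.** Fix $i$, and call $(t,t')$ *bad* if $\Phi_i(t-t')>\eta n$. This relation is symmetric, and $\Phi_i(0)=0$.

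For each value of $E$, consider the symmetric measures on bad pairs whose marginal is at most the conditional law of $t$. Choose one of largest total mass $m_i(E)$, and complete it to a coupling by placing the leftover mass on the diagonal. By (28), $\mathbb E\,m_i(E)\le c/(\eta L)$. By maximality, no two points with positive leftover mass form a bad pair.

The points with positive leftover mass for every $i$ therefore form an $\eta$-balanced set. Its conditional probability is at least $1-\sum_im_i(E)$, and by hypothesis its size is at most $2^{n(h-\eta)}$. Hence
$$H(t|E)\le1+n(h-\eta)+n\,\frac{pc\log|K|}{\eta L}.$$
The constant $c$ does not depend on $\mathbb F$, so we can choose $\mathbb F$ with $L\ge4pc\log|K|/\eta^2$. Comparison with (19) gives $n\eta/4\le1$, contrary to $n>4/\eta$. ∎

## Appendix: Functions of Almost Degree One

The following is a version of the Friedgut–Kalai–Naor theorem [19], which was extended to larger alphabets in [20]. We include a proof to show that the constant is computable.

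**Lemma 1.** *Let $G:\mathbb F_p^{n'}\to\mathbb F_p$, and let $w^j$ be defined as in Step 2 of the proof of Theorem 2. Suppose $w^0-1/p+\sum_{j\ge2}w^j\le\delta$. Then $G$ agrees with a bijective function of one coordinate, except with probability $O(\sqrt\delta)$. The constant is computable from $p$.*

*Proof.* We may assume that $\delta$ is small in terms of $p$. Write the indicator $I$ of one value of $G$ as $I=m+A+A'$. Here $m$ is its mean, $A=\sum_if_i(\xi_i)$ is its degree-one part, and $\|A'\|_2^2\le\delta$. Since $w^0-1/p$ is the sum of $(m-1/p)^2$ over the $p$ values, $|m-1/p|\le\sqrt\delta$. Put $v_i=\|f_i\|_2^2$.

From $I^2=I$ we get
$$(m+A)^2-(m+A)=A'(1-I-m-A).$$
The degree-two part of the left side is $Q=\sum_{i\ne j}f_if_j$. Hence
$$2\sum_{i\ne j}v_iv_j=\|Q\|_2^2\le\sqrt\delta\,\big\|Q\cdot(1+|A|)\big\|_2 .$$
We have $\sum_i\|f_i\|_\infty^2\le p\sum_iv_i\le p$. So $|Q|\le A^2+p$, and Hoeffding's inequality bounds the moments of $A$ in terms of $p$. Thus $\sum_{i\ne j}v_iv_j=O(\sqrt\delta)$.

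Since $\sum_iv_i\ge1/(4p)$, it follows that $\sum_iv_i-\max_iv_i=O(\sqrt\delta)$. After rounding, $I$ agrees with the indicator of a set of values of one coordinate, except with probability $O(\sqrt\delta)$. Its mean shows that this set is a single value. The $p$ indicators have disjoint supports, so they use the same coordinate and distinct values. ∎
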